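\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\let\le\leqslant \let\ge\geqslant
\theoremstyle{plain}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{TABC}{Theorem}
\renewcommand{\theTABC}{\Alph{TABC}}
\newtheorem*{COR*}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}\newcommand{\Met}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}\newcommand{\bL}{\mathbf L}
\DeclareMathOperator{\scal}{sc}\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\tr}{tr}
\newcommand{\const}{\mathrm{const}}

\title[Singularities of invariant Einstein metrics]{On the singularities of invariant Einstein metrics on a compact homogeneous space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
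The invariant Einstein metrics on a compact homogeneous space are the critical points of the scalar curvature on the space of invariant metrics of volume one. We determine the singularities of finite multiplicity that these critical points can have: all those defined over the real algebraic numbers, and no others. More generally, every jet with real algebraic coefficients occurs on a simply connected torus bundle over a power of $SU(4)/T$. After a finite extension of the transitive group, the isotropy summands of this bundle are pairwise inequivalent. Consequently, invariant Einstein deformations can be obstructed for the first time at any prescribed order, and the Ricci flow can converge to an Einstein metric more slowly than any prescribed negative power of time.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction. The local problem and its solution}

This paper concerns the local behaviour of the scalar curvature near an invariant Einstein metric.

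Let $M=G/H$ be a connected homogeneous space of a compact Lie group $G$. The groups may be disconnected, and $G^0,H^0$ denote their identity components. Let $\Met_1^G$ be the manifold of $G$-invariant metrics of volume $1$. The gradient of the scalar curvature $\scal:\Met_1^G\to\R$ is minus the traceless Ricci tensor $\ric^0$, so its critical points are the invariant Einstein metrics.

Much is known about this function in the large. B\"ohm, Wang and Ziller \cite{BWZ} proved that its critical set is compact when $\pi_1(M)$ is finite. B\"ohm \cite{Bo} and Graev \cite{Gr} showed that the critical set is nonempty if a certain polyhedron built from intermediate subalgebras is not contractible; see also \cite{BK}. To go from existence to a count, one needs to know what a single critical point can look like. The same question underlies the finiteness conjecture of \cite{BWZ}, which predicts that the critical points are isolated when the irreducible summands of the isotropy representation are pairwise inequivalent.

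Let $g\in\Met_1^G$ be Einstein with $\scal(g)>0$. By the splitting lemma, there are analytic coordinates $(\xi,w)$ centred at $g$ in which
\begin{equation}\label{eq:split}
\log\scal=\log\scal(g)+\phi(\xi)+\sum\pm w_i^2,\qquad \phi=O(|\xi|^3).
\end{equation}
The germ $\phi$ is unique up to \emph{equivalence}, that is, up to an analytic change of the variables $\xi$. We call it the \textbf{singularity} of $g$ on $G/H$. The invariant Einstein metrics near $g$ correspond to the critical points of $\phi$. The \emph{multiplicity} of $g$ is the Milnor number $\dim\R\{\xi\}/(\partial\phi)$.

For inequivalent summands with generic structure constants, Bettiol and Friedman \cite{BF} proved that there are finitely many solutions. Degenerate solutions do occur. The standard metric of $SU(4)/T$ is one \cite{La}, and in \cite{LW} the degenerate standard metrics of $SO(2n)/T$ are analysed by means of a cubic term. In the general deformation theory of Einstein metrics, Koiso \cite{Ko} found obstructions of second order, and the third order is studied in \cite{Na,Kr} for negative K\"ahler--Einstein metrics. As far as we know, the singularities of homogeneous Einstein metrics have been examined only to low order.

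Our main result is the following.

\begin{TABC}\label{A}
Let $m\ge1$ and $K\ge3$. Let $f$ be a polynomial in $\xi\in\R^m$ with real algebraic coefficients, all of whose monomials have degree between $3$ and $K$. Then there are a homogeneous space $M=G/H$ and an Einstein metric $g\in\Met_1^G$ with the following properties.
\begin{enumerate}
\item[a)] $G^0$ is a power of $SU(4)$, the group $H^0$ is a torus, and $M=G^0/H^0$ is simply connected.
\item[b)] The irreducible summands of the isotropy representation of $H$ are nontrivial and pairwise inequivalent.
\item[c)] The singularity of $g$, both on $G/H$ and on $G^0/H^0$, is
\[
cf(\xi)+O(|\xi|^{K+1})\qquad\text{for some }c>0.
\]
\end{enumerate}
\end{TABC}

Theorem \ref{A} follows from Propositions \ref{P:red}, \ref{P:real} and \ref{P:rat} below. It leads to a complete list of the singularities of finite multiplicity.

\begin{TABC}\label{B}
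Let $f=O(|\xi|^3)$ be a real analytic germ of finite Milnor number. The following are equivalent.
\begin{enumerate}
\item[1)] A positive multiple of $f$ is the singularity of an invariant Einstein metric on a compact homogeneous space.
\item[2)] The same holds on a simply connected space with $G$ and $H$ connected.
\item[3)] The same holds on a simply connected space with pairwise inequivalent isotropy summands.
\item[4)] A positive multiple of $f$ is equivalent to a polynomial with real algebraic coefficients.
\end{enumerate}
\end{TABC}

Thus the only restriction is arithmetic. Statements of this kind are called Murphy's law in algebraic geometry \cite{Va}. Already the germs $f=-\xi^{k+1}$ and $f=0$ have consequences.

\begin{COR*}
\textup{1)} For every $k\ge2$ there is a space as in \textup{a), b)} with an Einstein metric $g$ that is isolated in $\Met_1^{G^0}$ and has the following property. Some curve $g_t$ in $\Met_1^G$ with $g_0=g$ and $\dot g_0\ne0$ satisfies $\ric^0(g_t)=O(t^k)$, but no such curve in $\Met_1^{G^0}$ satisfies $\ric^0(g_t)=O(t^{k+1})$.

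\textup{2)} For all $m$ and $K$ there is a space as in \textup{a), b)} with an embedded $m$-parameter family $g_\xi\in\Met_1^G$ such that $\ric^0(g_\xi)=O(|\xi|^K)$.
\end{COR*}

These deformations are not induced by diffeomorphisms. Indeed, by b) there are no nonzero invariant $1$-forms, so every $G$-invariant symmetric tensor is divergence free.

The Ricci flow converges to a smooth limit at least at a polynomial rate, by the \L ojasiewicz inequality \cite{SW}. We show that no rate is valid for all Einstein metrics. The passage from a degenerate critical point to slow convergence is an idea of Adams and Simon \cite{AS}; for the Yamabe flow see \cite{CCR}.

\begin{TABC}\label{C}
For every $k\ge3$ there are a closed simply connected Einstein manifold $(M,g)$ with $\scal(g)>0$ and a solution $g_t$ of the volume-normalized Ricci flow converging smoothly to $g$, such that as $t\to\infty$
\[
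\inf_{\varrho\in\operatorname{Diff}(M)}\|\varrho^*g_t-g\|_{C^0}\asymp t^{-\frac1{k-2}},\qquad
\scal(g)-\scal(g_t)\asymp|\ric^0(g_t)|^{\frac k{k-1}}\asymp t^{-\frac k{k-2}}.
\]
\end{TABC}

We should say what is not proved. The finiteness conjecture is not decided here, because the space in Theorem \ref{A} depends on $K$. The Corollary shows only that the conjecture cannot follow from an obstruction of bounded order. Property b) uses a disconnected group $G$. Finally, Theorems \ref{A} and \ref{B} concern invariant metrics, and we do not examine non-invariant deformations.

The proof uses torus bundles over products, in the manner of Wang and Ziller \cite{WZ90}. The new ingredient is a finite group that permutes the factors of the base and splits the fibre into inequivalent pieces. The relative dimensions of these pieces are free rational parameters, and the reduced functional depends on them linearly. By varying them we can add any sufficiently small jet to the functional of the base. For a power of $SU(4)/T$, the latter contains a sum of cubes in as many variables as we like, and every jet occurs in a small deformation of a sum of cubes.

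In \S\,2 we deduce the other results from Theorem \ref{A}. In \S\,3 we describe the spaces and reduce the problem to one explicit function. Sections 4 and 5 are pure singularity theory, and \S\,6 completes the proof. A combinatorial lemma is placed in \S\,7.

\section{Proof of Theorems B and C}

Nothing in this section is used later.

\subsection{The classification}
Recall Tougeron's theorem \cite[\S6]{AGV}: a germ of finite Milnor number $\nu$ is equivalent to every germ with the same $(\nu+1)$-jet.

\begin{proof}[Proof of Theorem \ref{B}]
Assume 4), and apply Theorem \ref{A} to the polynomial with $K$ larger than both its degree and its Milnor number. Tougeron's theorem removes the remainder in c), which gives 2) and 3). Each of these implies 1).

Assume 1), and embed $G$ in an orthogonal group $O(N)$. Then $G$ and $H$ are real algebraic. Consider all pairs of nested subgroups of $O(N)$ defined by equations of a bounded degree. They form a semialgebraic family over $\Q$, and conjugacy is a semialgebraic equivalence relation on it. By definable choice \cite[Ch.~6]{vdD}, it has a semialgebraic set of representatives defined over $\Q$. This set is countable, since a compact Lie group has only countably many conjugacy classes of closed subgroups \cite{Pa}. Hence it is finite and consists of algebraic points.

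We may therefore assume that $G$ and $H$ are defined over the real algebraic numbers. So is the scale-invariant rational function $\scal^{\dim M}\cdot\det$ on the cone of invariant metrics. In an affine chart of the projectivized cone, a critical point of finite multiplicity has algebraic coordinates. The nonconstant Taylor coefficients of the logarithm of this function are then algebraic, and they remain so after the nondegenerate variables are eliminated. Tougeron's theorem gives 4).
\end{proof}

\begin{proof}[Proof of the Corollary]
In the coordinates \eqref{eq:split} we have $|\ric^0|\asymp|\partial\phi(\xi)|+|w|$. For 1), take $\phi=-c\xi^{k+1}$, so that $|\ric^0|\asymp|\xi|^k+|w|$. The $\xi$-axis is the required curve. Along a curve with $\ric^0=O(t^{k+1})$ we have $w=O(t^{k+1})$ and $\xi=o(t)$, so the initial velocity is zero. For 2), take $f=0$ and the family $w=0$.
\end{proof}

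\subsection{The Ricci flow}
\begin{proof}[Proof of Theorem \ref{C}]
Take a space from Theorem \ref{A} with $\phi=-c\xi^k$. On $\Met_1^G$ the normalized Ricci flow is the flow of $2\nabla\scal$. Its linearization at $g$ is self-adjoint, and its kernel is the $\xi$-axis. So there is a locally invariant centre curve $w=w(\xi)$ with $w(0)=w'(0)=0$ \cite{Ca}.

On this curve $\nabla\scal=a(\xi)(\partial_\xi+w'(\xi)\partial_w)$ for some function $a$. Pair this vector with $\partial_\xi$ and with $\partial_w$. For small $\xi>0$ we obtain $-a\asymp\xi^{k-1}$ and $w=O(\xi^{k-1})$. A solution starting at small $\xi>0$ therefore satisfies $-\dot\xi\asymp\xi^{k-1}$, whence $\xi\asymp t^{-1/(k-2)}$. Moreover,
\[
|\ric^0|\asymp\xi^{k-1},\qquad \scal(g)-\scal(g_t)\asymp\xi^k,\qquad \|g_t-g\|_{C^0}=O(\xi).
\]
The lower bound modulo diffeomorphisms is Lemma \ref{L:spec}.
\end{proof}

\section{The choice of the model}

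\subsection{The flag manifold}
Let $B=SU(4)/T$, and let $Q$ be minus the Killing form. The six positive roots correspond to the edges of a tetrahedron. An invariant metric on $B$ equals $e^{u_\alpha}Q$ on the plane of the root $\alpha$. By the formula of \cite{WZ86}, its scalar curvature is
\[
S_B(u)=\sum_\alpha e^{-u_\alpha}-\frac18\sum_{\{\alpha,\beta,\gamma\}}
\bigl(e^{u_\alpha-u_\beta-u_\gamma}+e^{u_\beta-u_\gamma-u_\alpha}+e^{u_\gamma-u_\alpha-u_\beta}\bigr),
\]
where the second sum runs over the four faces. Expanding, we find
\begin{equation}\label{eq:quad}
8S_B(u)=36-6\sum_\alpha u_\alpha+\frac12\sum_{\{\alpha,\beta,\gamma\}}(u_\alpha+u_\beta+u_\gamma)^2+O(|u|^3).
\end{equation}

Choose coordinates $q_1,q_2,q_3$ on the Cartan subalgebra $\mathfrak t$ in which the positive roots are $q_i\pm q_j$, $i<j$. The Weyl group $W$ acts by permutations and even sign changes, and the sign changes form the Klein group $V$. A vector $u$ is fixed by $V$ exactly when it takes equal values on opposite edges. We then write $u=(u_1,u_2,u_3)$, where $u_k$ belongs to $q_i\pm q_j$ and $\{i,j,k\}=\{1,2,3\}$.

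The quadratic term in \eqref{eq:quad} is positive semidefinite. Its kernel is the plane of $V$-fixed vectors
\[
(u_1,u_2,u_3)=(s+\sqrt3\,t,\ s-\sqrt3\,t,\ -2s).
\]
On this plane,
\begin{equation}\label{eq:cub}
8S_B=16\sum e^{-u_k}-4\sum e^{2u_k}=36+48(s^3-3st^2)+O(|u|^4).
\end{equation}

Fix $n\ge3$. For $u=(u^1,\dots,u^n)\in\R^{6n}$ put $S(u)=\sum_aS_B(u^a)$. We use the subspaces
\[
E\subset X_0\subset X\subset\R^{6n}.
\]
Here $X$ is the hyperplane $\sum u^a_\alpha=0$, and $X_0$ is the fixed subspace of the diagonal action of $V$ on $X$. The space $E$ is the sum of the $n$ kernel planes, with coordinates $s_a,t_a$. Thus $dS(0)$ vanishes on $X$, and the Hessian $S''(0)$ is positive semidefinite on $\R^{6n}$ with kernel $E$.

A \emph{charge} is a vector $q=(q^1,\dots,q^n)\in\mathfrak t^n$ whose $3n$ coordinates are nonzero rational numbers. Put
\[
L_q(u)=\sum_{a,\alpha}\alpha(q^a)^2e^{-2u^a_\alpha},\qquad h_q=\log(S^2/L_q).
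\]
Let $\mu=(\mu_q)$ be a signed measure on a finite set $\cQ$ of charges, with total mass $|\mu|=\sum\mu_q$. The central object of the paper is the function
\begin{equation}\label{eq:Psi}
\Psi_\mu=12n\log S+h_\mu,\qquad h_\mu=\sum_q\mu_qh_q,
\end{equation}
defined near $0$ in $X$.

\subsection{The torus bundles}
Suppose that all $\mu_q$ are positive and rational, and that $|\mu|<1/2$. Lemma \ref{L:char} provides a group $\Gamma=(\Z/N)^r$ with $N\ge3$, and disjoint sets $A_q$ of characters of $\Gamma$ of order $N$. Each $A_q$ is stable under Galois conjugation, and with $A=\bigcup A_q$,
\begin{equation}\label{eq:A}
|A_q|=\mu_q|\Gamma|,\qquad |A\cap\chi A|\le5|\mu|^2|\Gamma|\quad\text{for every character }\chi\ne1.
\end{equation}
Let $U_q\subset\R^\Gamma$ be spanned by the real and imaginary parts of the characters in $A_q$. It is defined over $\Q$ and has dimension $|A_q|$.

Let $G^0$ be the product of copies of $SU(4)$ indexed by $(a,\omega)\in\{1,\dots,n\}\times\Gamma$. The group $\Gamma$ permutes them by translation. In the Cartan subalgebra $\mathfrak t^n\otimes\R^\Gamma$ put
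\[
\mathfrak f=\bigoplus_q\,q\otimes U_q,\qquad \mathfrak h=\mathfrak f^\perp.
\]
The subspace $\mathfrak h$ is rational and $\Gamma$-invariant, so it is the Lie algebra of a $\Gamma$-invariant torus $H^0$. Set
\[
G=G^0\rtimes\Gamma,\qquad H=H^0\rtimes\Gamma,\qquad M=G/H.
\]
Then $M$ is a principal torus bundle over $B^{n|\Gamma|}$, of dimension $D=|\Gamma|(12n+|\mu|)$. Property a) of Theorem \ref{A} is clear.

\begin{LEM}\label{L:iso}
The root planes of $G^0$ are nontrivial and pairwise inequivalent $H^0$-modules, and $G/H$ has property \textup{b)}.
\end{LEM}

\begin{proof}
A nonzero vector of $\mathfrak f$ has a nonzero component for every index $a$, since the spaces $U_q$ are independent and all $q^a\ne0$. A root, or a sum or difference of two distinct positive roots, involves at most two indices $a$. As $n\ge3$, it does not vanish on $\mathfrak h$. This proves the first claim.

The group $\Gamma$ permutes transitively the planes with given $a$ and $\alpha$. Their sums are therefore $6n$ inequivalent irreducible $H$-modules. On $\mathfrak f$ the torus $H^0$ acts trivially, and $\Gamma$ acts by distinct nontrivial characters.
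\end{proof}

Accordingly, a $G^0$-invariant metric consists of a family $\mathbf u=(u^\omega)_{\omega\in\Gamma}$ of vectors of $\R^{6n}$ and a positive definite operator $Z$ on $\mathfrak f$. The bundle projection is a Riemannian submersion with flat, totally geodesic fibres; compare \cite{KWZ}. O'Neill's formula \cite[9.37]{Be} gives
\[
\scal=\widetilde S-\tfrac12\tr(Z\bL),\qquad \widetilde S=\sum_\omega S(u^\omega).
\]
Here $\bL$ is the sum, over the positive roots of $G^0$, of the forms $e^{-2u_\alpha}\,\alpha\otimes\alpha$ restricted to $\mathfrak f$. In the basis $|\Gamma|^{-1/2}q\otimes\psi$, $\psi\in A_q$, of $\mathfrak f\otimes\C$, this form has the matrix
\begin{equation}\label{eq:L}
\bL_{\psi\psi'}=\frac1{|\Gamma|}\sum_\omega\psi(\omega)\overline{\psi'(\omega)}
\sum_{a,\alpha}\alpha(q^a)\,\alpha(q'^a)\,e^{-2u^{\omega,a}_\alpha}.
\end{equation}

Modulo scaling, we may assume that the coordinates of $\mathbf u$ sum to zero. Up to a constant, the function $D\log\scal$ on $\Met_1^{G^0}$ then becomes
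\[
D\log\bigl(\widetilde S-\tfrac12\tr Z\bL\bigr)+\log\det Z .
\]
Its Hessian in $Z$ is negative definite, and its maximum is attained at $Z=2\widetilde S\,\bL^{-1}/(D+|A|)$. Eliminating $Z$ leaves, up to a constant,
\[
\widetilde\Psi(\mathbf u)=(D+|A|)\log\widetilde S-\log\det\bL .
\]
If all $u^\omega$ equal $u$, then \eqref{eq:L} is diagonal with entries $L_q(u)$. In that case $\widetilde\Psi=|\Gamma|\,\Psi_\mu(u)+\const$.

\subsection{Reduction to $X_0$}
At a point $p\in X$ define a quadratic form on $\R^{6n}$ by
\[
\Theta(v)=(12n+2|\mu|)\frac{S''(v)}S-\sum_q\mu_q\frac{L_q''(v)}{L_q},
\]
where primes denote derivatives in the direction $v$. For $v\in X$ we have
\begin{equation}\label{eq:Theta}
\Theta(v)=\Psi_\mu''(v)+(12n+2|\mu|)\Bigl(\frac{S'(v)}S\Bigr)^2-\sum_q\mu_q\Bigl(\frac{L_q'(v)}{L_q}\Bigr)^2 .
\end{equation}

\begin{PROP}\label{P:red}
Let $\cQ$ be $V$-invariant. There is a constant $C$, depending only on $\cQ$, with the following property. Let $\mu$ be a small, positive, rational, $V$-invariant measure on $\cQ$, and let $p$ be a critical point of $\Psi_\mu|_{X_0}$ near $0$. Suppose that at $p$
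\begin{equation}\label{eq:neg}
\Theta(v)<-C|\mu|^2|v|^2\qquad\text{for all }0\ne v\in E .
\end{equation}
Then $p$ determines a $G$-invariant Einstein metric. Its singularity, both on $G/H$ and on $G^0/H^0$, is $|\Gamma|/D$ times the singularity of $\Psi_\mu|_{X_0}$ at $p$.
\end{PROP}

\begin{proof}
Suppose a function is invariant under a finite orthogonal group. Then its derivative in the directions normal to the fixed subspace vanishes along that subspace. Suppose also that the normal Hessian is nondegenerate. By the Morse lemma with parameters, the function is then equivalent to its restriction plus a nondegenerate quadratic form. We apply this first to $V$ and then to $\Gamma$.

For $V$, the normal Hessian of $\Psi_\mu$ is close to the restriction of $\frac83S''(0)$ to $X\cap X_0^\perp$, which is positive definite.

For $\Gamma$, the normal directions are the families $\mathbf v=(v^\omega)$ with $\sum v^\omega=0$. For these $\widetilde S'(\mathbf v)=0$, and \eqref{eq:L} gives
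\[
\widetilde\Psi''(\mathbf v)=\sum_\omega\Theta(v^\omega)+\tr\bigl((\bL^{-1}\bL')^2\bigr).
\]
Put $\hat v(\chi)=|\Gamma|^{-1}\sum_\omega\chi(\omega)v^\omega$, so that $\hat v(1)=0$. By \eqref{eq:L}, \eqref{eq:A} and Parseval's identity,
\begin{align*}
0\le\tr\bigl((\bL^{-1}\bL')^2\bigr)
&\le C_1\sum_{\psi,\psi'\in A}|\hat v(\psi\overline{\psi'})|^2
=C_1\sum_{\chi\ne1}|A\cap\chi A|\,|\hat v(\chi)|^2\\
&\le5C_1|\mu|^2\sum_\omega|v^\omega|^2 ,
\end{align*}
where $C_1$ depends only on $\cQ$. Take $C=5C_1$. By \eqref{eq:neg}, the form $\widetilde\Psi''$ is negative definite on the families with values in $E$. It is positive definite on those with values in $E^\perp$, because $\Theta$ is close to $\frac83S''(0)$. These two subspaces are complementary, so the normal Hessian is nondegenerate.
\end{proof}

From now on all functions are restricted to $X_0$, and all measures are $V$-invariant.

\section{Definitions}

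\subsection*{Conjugate points}
Fix $f$ and $K$ as in Theorem \ref{A}. Let $\Bbbk=\Q(\vartheta)\subset\R$ be a number field of degree $b$ containing the coefficients of $f$. Since $\mu$ has to be rational, we must treat all conjugates of $f$ together. Let $\sigma$ run over the embeddings of $\Bbbk$ in $\C$, and put
\[
\A=\Bbbk\otimes_\Q\R=\{(a_\sigma)\in\C^b:a_{\bar\sigma}=\overline{a_\sigma}\}.
\]
The field $\Bbbk$ is dense in $\A$. Let $J$ be the real vector space of $K$-jets in $\xi$ with coefficients in $\A$ and without constant term. Then $f\in J$. A reader interested only in rational $f$ may take $\A=\R$.

\subsection*{Realizations}
Let $Y$ be a real vector space. Let $F$ be a holomorphic function on an open subset of $Y\otimes\C$ that commutes with complex conjugation. Let $p=(p_\sigma)$ be $b$ distinct points of this subset with $p_{\bar\sigma}=\overline{p_\sigma}$.

Suppose that $(\xi,w)$ are real affine coordinates on $Y$ such that, at each $p_\sigma$, we have $\xi=0$ and $F_w=0$, and $F_{ww}$ is invertible. Solving $F_w=0$ gives sections $\gamma_\sigma(\xi)=(\xi,w_\sigma(\xi))$ through the points $p_\sigma$. Put
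\[
j(F)=\bigl(F\circ\gamma_\sigma-F(p_\sigma)\bigr)_\sigma\in J.
\]
We say that $F$ \textbf{realizes} $f$ at $p$ if, in some such coordinates,
\begin{enumerate}
\item[(i)] $j(F)=cf$ for a real number $c>0$;
\item[(ii)] the map $Y^*\to J$, $\ell\mapsto(\ell\circ\gamma_\sigma-\ell(p_\sigma))_\sigma$, is onto.
\end{enumerate}

This property is preserved by affine changes of variables and by multiplication by a positive constant. It is also preserved if we add a quadratic form in new variables that is nondegenerate at each $p_\sigma$. The coefficients of this form may depend on the old variables.

\begin{LEM}[stability]\label{L:stab}
Let $F$ realize $f$ at $p$. Let $F_\varepsilon$ and $T_\varepsilon\ell$ be holomorphic functions that commute with conjugation, where $T_\varepsilon\ell$ depends linearly on $\ell\in Y^*$. Suppose that $F_\varepsilon\to F$ and $T_\varepsilon\ell\to\ell$ uniformly near the points $p_\sigma$ as $\varepsilon\to0$. Then for small $\varepsilon$ there are $\ell_\varepsilon\to0$ and $p_\varepsilon\to p$ such that $F_\varepsilon+T_\varepsilon\ell_\varepsilon$ realizes $f$ at $p_\varepsilon$.
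\end{LEM}

\begin{proof}
By the implicit function theorem, the maps $j_\varepsilon(\ell)=j(F_\varepsilon+T_\varepsilon\ell)$ are defined on a fixed neighbourhood of $\ell=0$. They converge in $C^1$ to $j_0(\ell)=j(F+\ell)$. Since $F_w=0$ along the sections, the differential of $j_0$ at $0$ is the map in (ii). So $j_0$ is a submersion at $0$, and $j_\varepsilon$ takes the value $cf$ at points $\ell_\varepsilon\to0$. The remaining conditions are open.
\end{proof}

\section{A theorem on sums of cubes}

\begin{THM}\label{T:cubes}
There is $n\ge3$ with the following property. There are arbitrarily small real polynomials $P$ of degree at most $2$ such that
\[
y_1^3+\dots+y_n^3+P(y)
\]
realizes $f$ at points arbitrarily close to $0$.
\end{THM}

\begin{proof}
1) \emph{Some real polynomial of degree at most $3$ realizes $f$.} We use the familiar device of lowering the degree by Lagrange multipliers. Let $\pi(\theta)$ be the minimal polynomial of $\vartheta$. Write $f=\tilde f(\vartheta,\xi)$, where $\tilde f\in\Q[\theta,\xi]$ has degree less than $b$ in $\theta$.

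Introduce a variable $v_{\mathsf m}$ for each monomial $\mathsf m=\theta^i\xi^\beta\ne1$ with $i\le b$ and $|\beta|\le K$, identifying $v_{\xi_k}$ with $\xi_k$. Let $[\tilde f]$ and $[\pi]$ be the affine functions obtained by replacing each $\mathsf m$ by $v_{\mathsf m}$. For each $\mathsf m$ of degree at least $2$, choose a factorization $\mathsf m=\mathsf m'\mathsf m''$ into nonconstant monomials. With further variables $\lambda$ and $\lambda_{\mathsf m}$, put
\[
F_1=[\tilde f]+\lambda[\pi]+\sum_{\deg\mathsf m\ge2}\lambda_{\mathsf m}\,(v_{\mathsf m}-v_{\mathsf m'}v_{\mathsf m''}).
\]
Let $w$ consist of all the variables except $\xi$.

The derivatives of $F_1$ in the multipliers vanish exactly when $v_{\mathsf m}=\sigma(\vartheta)^i\xi^\beta$ for some $\sigma$ and all $\mathsf m$. Let $\Delta$ be the Jacobian matrix of these equations with respect to the variables $v_{\mathsf m}$ other than $\xi$. It is square. It is invertible because the equations for the monomials are triangular and $\pi$ has simple roots. Hence the remaining equations $(F_1)_w=0$ determine the multipliers, and
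\[
(F_1)_{ww}=\begin{pmatrix}*&\Delta^{t}\\ \Delta&0\end{pmatrix}
\]
is invertible. We obtain $b$ distinct conjugate points with $j(F_1)=f$. The linear forms $v_{\mathsf m}$ with $i<b$ and $\beta\ne0$ are mapped to a basis of $J$, so (ii) holds.

2) \emph{Passage to a sum of cubes.} The cubic part of $F_1$ is a sum $\sum_{a=1}^n\ell_a^3$ of cubes of real linear forms. By adding pairs $\ell,-\ell$, we may assume that $n\ge3$ and that the $\ell_a$ span the dual space. They then identify the domain of $F_1$ with a subspace $Y'\subset\R^n$. Thus $F_1$ is the restriction to $Y'$ of $\sum y_a^3+P_0(y)$, for some $P_0$ of degree at most $2$.

Write $y=y'+\varepsilon y''$ with $y'\in Y'$ and $y''\in Y'^\perp$. As a function of $(y',y'')$,
\[
\sum y_a^3+P_0(y)+|y''|^2\longrightarrow F_1(y')+|y''|^2\qquad(\varepsilon\to0).
\]
The limit realizes $f$. Apply Lemma \ref{L:stab} with $T_\varepsilon\ell=\ell$, and fix a small $\varepsilon$. We obtain a polynomial $F_2=\sum y_a^3+P(y)$ with $\deg P\le2$ that realizes $f$ at some $p$.

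3) \emph{Rescaling.} The polynomial $\delta^3F_2(y/\delta)=\sum y_a^3+\delta^3P(y/\delta)$ realizes $f$ at $\delta p$. Let $\delta\to0$.
\end{proof}

Fix this number $n$ for the rest of the proof.

\section{The measure $\mu$. Proof of Theorem A}

\subsection{The charges span all jets}

\begin{LEM}\label{L:span}
For every $d$, the $d$-jets of the functions $h_q$ at $0\in X_0$ span the space of all $d$-jets modulo constants.
\end{LEM}

\begin{proof}
Number the $3n$ functions $e^{-2u^a_k}$ on $X_0$ as $Y_1,\dots,Y_{3n}$. On $X_0$ we have $L_q=\sum\beta_iY_i$, where the coefficient of $e^{-2u^a_k}$ is $2\bigl((q_i^a)^2+(q_j^a)^2\bigr)$. The vectors $\beta$ arising from charges are Zariski dense in $\R^{3n}$.

Let $\Lambda$ be a linear functional on jets that annihilates the constants and all $h_q$. Then $\Lambda(\log\sum\beta_iY_i)$ is a rational function of $\beta$ which is constant on a Zariski dense set. Hence it is constant.

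The functions $\zeta_i=Y_i/Y_1-1$, $i\ge2$, are local coordinates on $X_0$. For arbitrary $\beta_2,\dots,\beta_{3n}$, take $\beta_1=1-\sum_{i\ge2}\beta_i$. Comparing with the case $\beta_2=\dots=\beta_{3n}=0$, we obtain
\[
\Lambda\log\Bigl(1+\sum_{i\ge2}\beta_i\zeta_i\Bigr)=0 .
\]
So $\Lambda$ annihilates every power of every linear form in $\zeta$, and $\Lambda=0$.
\end{proof}

Put $d_0=b(K+2)$ and $d=2d_0$. Choose a finite set $\cQ$ of charges that is invariant under $W^n\rtimes S_n$ and whose functions $h_q$ span the $d$-jets. On $X_0$, the function $h_q$ depends only on the $V$-orbit of $q$. So there is a linear map $\tau$, from real polynomials $R$ of degree at most $d$ on $X_0$ to $V$-invariant signed measures on $\cQ$, such that
\begin{equation}\label{eq:tau}
h_{\tau(R)}=R+\const+O(|u|^{d+1}).
\end{equation}

Let $\nu$ be the counting measure on $\cQ$. The function $h_\nu$ is invariant under $W^n\rtimes S_n$. This group has no nonzero fixed vector in $X_0$, and it acts irreducibly on $E$. Hence $dh_\nu(0)=0$, and
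\begin{equation}\label{eq:kappa}
h_\nu|_E=\const-\kappa\sum(s_a^2+t_a^2)+O(|u|^3)
\end{equation}
for some $\kappa$. We have $\kappa>0$, because $S|_E$ is constant to second order and each $\log L_q$ has positive definite Hessian on $X_0$.

The forms $dh_q(0)=-dL_q(0)/L_q(0)$ span $X_0^*$. So there is $\kappa'>0$ such that, at the point $0$,
\begin{equation}\label{eq:kappa2}
\sum_q\bigl(L_q'(v)/L_q\bigr)^2\ge8\kappa'|v|^2,\qquad v\in E .
\end{equation}

\subsection{A real measure}

\begin{PROP}\label{P:real}
There are a positive real measure $\mu$ on $\cQ$ and points $p=(p_\sigma)$ in $X_0\otimes\C$, both arbitrarily small, with the following properties.
\begin{enumerate}
\item[1)] $\Psi_\mu$ realizes $f$ at $p$.
\item[2)] Every conjugation-symmetric family of $(K+1)$-jets at the points $p_\sigma$, modulo constants at each point, is induced by $h_{\mu'}$ for some real signed measure $\mu'$ on $\cQ$.
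\item[3)] Inequality \eqref{eq:neg} holds at the real point $p_{\sigma_0}$, where $\sigma_0$ is the inclusion $\Bbbk\subset\R$.
\end{enumerate}
\end{PROP}

\begin{proof}
Write the points of $X_0$ as
\[
u=\varepsilon\eta+\varepsilon^{3/2}z,\qquad \eta=(s,t)\in E,\quad z\in X_0\cap E^\perp .
\]
Let $R_1$ be a linear form and $R_2$ a quadratic form on $E$, to be chosen below. For a linear form $\ell=\ell_1(\eta)+\ell_2(z)$, put
\[
\mu=\varepsilon\bigl(\nu+\tau(R_2)\bigr)+\varepsilon^2\tau(R_1+\ell_1)+\varepsilon^{3/2}\tau(\ell_2).
\]
Here the forms on $E$ and on $X_0\cap E^\perp$ are extended to $X_0$ by orthogonal projection.

Since $S(0)=9n/2$, formulas \eqref{eq:quad}, \eqref{eq:cub}, \eqref{eq:tau} and \eqref{eq:kappa} give
\[
\varepsilon^{-3}\bigl(\Psi_\mu(u)-\Psi_\mu(0)\bigr)\longrightarrow F_0+\ell
\]
locally uniformly in the complex variables $(\eta,z)$, where
\[
F_0=16\sum(s_a^3-3s_at_a^2)-\kappa\sum(s_a^2+t_a^2)+R_2(\eta)+R_1(\eta)+\mathcal H(z)
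\]
and $\mathcal H$ is a positive definite quadratic form.

Substitute $s_a=\kappa/48+y_a$. Up to a function affine in $y$, the first two sums become
\[
16\sum y_a^3-\sum(2\kappa+48y_a)\,t_a^2 .
\]
Take $P$ from Theorem \ref{T:cubes}. Let $R_2$ be $16$ times the quadratic part of $P$, evaluated at $s$. Choose $R_1$ so that, up to a constant,
\[
F_0=16\Bigl(\sum y_a^3+P(y)\Bigr)-\sum(2\kappa+48y_a)\,t_a^2+\mathcal H(z).
\]
We take $P$ and its points of realization so small that the following three conditions hold:
\begin{itemize}
\item $\nu+\tau(R_2)\ge\nu/2$;
\item $\operatorname{Re}(2\kappa+48y_a)>0$ at each of these points;
\item $F_0''(v)\le\kappa'|v|^2$ for $v\in E$ at the point belonging to $\sigma_0$.
\end{itemize}
The last condition can be met because the Hessian in $y$ is small and the Hessian in $t$ is negative.

Now $F_0$ realizes $f$, with $t=0$ and $z=0$. Lemma \ref{L:stab} gives 1) for small $\varepsilon$, with $\ell\to0$. The measure $\mu$ is positive, and both $\mu$ and $p$ are $O(\varepsilon)$.

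For 2), let $R(\eta,z)$ be a polynomial of degree at most $d_0$. As a polynomial in $u$, it has coefficients $O(\varepsilon^{-3d_0/2})$. By \eqref{eq:tau}, up to a constant it differs from some $h_{\mu'}$ by $O(\varepsilon^{d+1-3d_0/2})$ on bounded sets of $(\eta,z)$, and this error tends to $0$. In the coordinates $(\eta,z)$, the points $p_\sigma$ converge to $b$ distinct points. Polynomials of degree $d_0$ interpolate arbitrary $(K+1)$-jets at $b$ distinct points. Since surjectivity is an open condition, 2) holds for small $\varepsilon$.

For 3), let $v\in E$ be a unit vector. At $p_{\sigma_0}$ we have $\Psi_\mu''(v)\le\varepsilon(\kappa'+o(1))$ and $S'(v)=O(\varepsilon)$. By \eqref{eq:kappa2}, the last sum in \eqref{eq:Theta} is at least $\varepsilon(4\kappa'-o(1))$. Hence $\Theta(v)\le-2\kappa'\varepsilon$ for small $\varepsilon$, whereas $|\mu|^2=O(\varepsilon^2)$.
\end{proof}

\subsection{A rational measure}

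\begin{PROP}\label{P:rat}
Arbitrarily close to $\mu$ and $p_{\sigma_0}$ there are a rational measure $\mu^*$ and a point $p^*\in X_0$ such that $p^*$ is a critical point of $\Psi_{\mu^*}$ with singularity $c^*f+O(|\xi|^{K+1})$, where $c^*>0$.
\end{PROP}

\begin{proof}
Let $\gamma=(\gamma_\sigma)$ be the $K$-jets of the sections in the realization of Proposition \ref{P:real}. Let $c$ be its constant, and let $v_1,\dots,v_l\in X_0$ be the coordinate vectors of the variables $w$. The measure $\mu$ solves the following system in $\A[\xi]/(\xi)^{K+1}$:
\begin{equation}\label{eq:sys}
\Psi_\mu\circ\gamma-\Psi_\mu(\gamma(0))=cf,\qquad
(\partial_{v_i}\Psi_\mu)\circ\gamma=0\quad(i=1,\dots,l).
\end{equation}
For fixed data $(\gamma,v_i,c)$, this system is affine in the values of $\mu$ on the $V$-orbits.

Its linear part maps onto $J\oplus\bigl(\A[\xi]/(\xi)^{K+1}\bigr)^l$. Indeed,
\begin{equation}\label{eq:coord}
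(\xi,w)\longmapsto\gamma_\sigma(\xi)+\sum w_iv_i
\end{equation}
is a system of local coordinates at $p_\sigma$. By Proposition \ref{P:real}, 2), we can prescribe in these coordinates any jets of the form $a_0(\xi)+\sum w_ia_i(\xi)$ with $\deg a_i\le K$ and $a_0(0)=0$. Consequently, after a small change of the data, \eqref{eq:sys} still has a surjective linear part and a solution close to $\mu$.

Change the data so that $c$ and the $v_i$ are rational, and so that the jets $x^a_k=\exp\gamma^a_k$ have coefficients in $\Bbbk$. This is possible because $\Bbbk$ is dense in $\A$ and the only constraint, $\prod x^a_k=1$, can be solved for one of the factors.

The functions $S$ and $L_q$ are Laurent polynomials over $\Q$ in the variables $x=e^u$, and $\partial/\partial u=x\,\partial/\partial x$. So for the new data all coefficients of \eqref{eq:sys} lie in $\Bbbk$. The system is therefore the real form of a linear system over $\Q$, and its rational solutions are dense among its real solutions. Let $\mu^*$ be a rational solution close to $\mu$. Let $c^*$ be the new constant, and put $p^*=\gamma_{\sigma_0}(0)$ for the new $\gamma$.

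In the coordinates \eqref{eq:coord} at $p^*$, the Hessian of $\Psi_{\mu^*}$ in $w$ is still nondegenerate. By \eqref{eq:sys}, the solution of $\partial_w\Psi_{\mu^*}=0$ satisfies $w=O(|\xi|^{K+1})$. Along it, $\Psi_{\mu^*}=\const+c^*f+O(|\xi|^{K+1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Positivity of the measure and inequality \eqref{eq:neg} are open conditions, so they hold for $\mu^*$ and $p^*$. Construct $G/H$ from $\mu^*$ as in \S\,3.2. It has properties a) and b) by Lemma \ref{L:iso}, and property c) by Propositions \ref{P:red} and \ref{P:rat}.
\end{proof}

\subsection{The distance to the orbit of $g$}
It remains to prove the lemma used for Theorem \ref{C}.

\begin{LEM}\label{L:spec}
Let $g$ be the metric just constructed, and let $h\ne0$ lie in the kernel of the Hessian of $\scal$ on $\Met_1^G$ at $g$. Let $g_\xi=g+\xi h+o(\xi)$ be a curve in $\Met_1^G$. Then there is $c>0$ such that $\|\varrho^*g_\xi-g\|_{C^0}\ge c|\xi|$ for small $\xi$ and all diffeomorphisms $\varrho$.
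\end{LEM}

\begin{proof}
Consider the functions $kT\mapsto Q(\operatorname{Ad}(k)q,q')$ on $B$, where $q\in\mathfrak t$ and $q'\in\mathfrak{su}(4)$. The Laplacian acts on them through $q$, by the operator $2\sum_\alpha e^{-u_\alpha}\alpha\otimes\alpha$ on $\mathfrak t$. Pull these functions back from the factor $(a,\omega)$ to $M$. The fibres are totally geodesic, so the eigenvalues of this operator at $u=u^a$ are Laplace eigenvalues of $M$. For $V$-fixed $u^a$ the operator is diagonal, with entries a fixed multiple of $e^{-u^a_i}+e^{-u^a_j}$, $i\ne j$.

The base components of both $g$ and $h$ are $V$-fixed, by the proof of Proposition \ref{P:red}. The base component of $h$ is nonzero, because the Hessian in $Z$ is definite. Hence one of the diagonal entries has a nonzero derivative along $h$. So $g_\xi$ has a Laplace eigenvalue $\lambda+\lambda'\xi+o(\xi)$, where $\lambda$ is an eigenvalue of $g$ and $\lambda'\ne0$.

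The spectrum of $g$ is discrete, so this eigenvalue lies at distance at least $|\lambda'\xi|/2$ from it when $\xi$ is small. On the other hand, by the minimax principle, this distance is $O(\|\varrho^*g_\xi-g\|_{C^0})$.
\end{proof}

\section{Addendum. On sets of characters}

We write the character group of $(\Z/N)^r$ additively, as $(\Z/N)^r$. Call a \emph{class} the set of generators of a cyclic subgroup of order $N$. The classes are the Galois orbits of the characters of order $N$, and each has $\varphi(N)$ elements, where $\varphi$ is Euler's function.

\begin{LEM}\label{L:char}
Let $\mu_q$ be finitely many positive rational numbers with $|\mu|<1/2$. Then there are $N\ge3$, an integer $r$, and disjoint unions of classes $A_q\subset(\Z/N)^r$ that satisfy \eqref{eq:A}.
\end{LEM}

\begin{proof}
Take $N=k!\ge6$ divisible by the denominators of the $\mu_q$, and let $r\to\infty$. Every prime factor of $\varphi(N)$ divides $N$. So for large $r$, each $\mu_qN^r$ is a multiple of $\varphi(N)$. The proportion of elements of order $N$ tends to $1$.

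Select each class independently with probability $2|\mu|$, and let $A'$ be the union of the selected classes. The expectation of $|A'|$ is $(2|\mu|+o(1))N^r$.

Let $\chi\ne0$. If $v$ and $v-\chi$ lie in the same class, then $(1-u)v=\chi$ for some $u\not\equiv1\pmod N$. For each $u$, this equation has at most $(N/2)^r$ solutions. Hence the expectation of $|A'\cap(A'+\chi)|$ is at most $(4|\mu|^2+o(1))N^r$, uniformly in $\chi$.

Changing the decision about one class changes each of these $N^r$ random variables by at most $2N$. By the bounded differences inequality \cite{McD}, each of them deviates from its expectation by $|\mu|^2N^r/2$ or more with probability at most $2\exp(-|\mu|^4N^{r-2}/8)$. So for large $r$ there is a choice with
\[
|A'|\ge|\mu|N^r,\qquad |A'\cap(A'+\chi)|\le5|\mu|^2N^r\quad\text{for all }\chi\ne0.
\]
Choose the sets $A_q$ inside $A'$.
\end{proof}

\end{document}
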